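\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fN}{\mathfrak N}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\Sl}{\mathfrak{sl}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\U}{\mathrm U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ad}{ad}
\allowdisplaybreaks

\begin{document}

\title[Bethe vectors and their norms]{Bethe vectors and their norms for quantum affine superalgebras}
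\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the algebraic Bethe ansatz and Gaudin's norm formula from the Drinfeld realisation, by an argument that does not depend on the type. It applies to all twisted and untwisted quantum affine algebras and to the quantum affine superalgebras of types $\Sl(m|n)^{(1)}$ ($m\ne n$), $\osp(m|2n)^{(1)}$, $D(2,1;\alpha)^{(1)}$, $\Sl(1|2n)^{(2)}$ and $\osp(2|2n)^{(2)}$. In particular, every isolated admissible solution of the Bethe equations gives a nonzero eigenvector of the transfer matrices.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A module over a quantum affine superalgebra is the state space of an integrable lattice model, and the Bethe ansatz is the proposed solution of that model. It predicts that the solutions of a system of algebraic equations, read off from the Dynkin diagram, give eigenvectors of all transfer matrices. Gaudin's hypothesis \cite{GMW} adds that the squared norm of such a vector is the Jacobian of the system.

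These predictions have mostly been established one series at a time. Eigenvectors were constructed in type $A$ by the nested ansatz \cite{KR, BR}, for other classical series by calculations with explicit $R$-matrices (see \cite{GM, LP} and references therein), and in simply laced types through quiver varieties \cite{AO}. Enriquez, Khoroshkin and Pakuliak \cite{EKP} used the Drinfeld realisation to define candidates for Bethe vectors for every untwisted quantum affine algebra. These were shown to be eigenvectors for $\gl_n$ in \cite{FKPR}. The norm formula was proved by Korepin for $\gl_2$ \cite{Ko}, by Reshetikhin for $\gl_3$ \cite{Re} and by Tarasov and Varchenko for $\gl_n$ \cite{TV}, and later for the rational models of types $\gl(m|n)$ and $\mathfrak o_{2n+1}$ \cite{HLPRS, LPR}. The theorems of \cite{FH, FJMM} hold for all untwisted quantum affine algebras but go in the other direction: they start from an eigenvalue and arrive at the equations.

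We prove both predictions in Theorem \ref{main}, for any Hopf superalgebra with a Drinfeld realisation that satisfies a condition on the coproduct (Definition \ref{def:DR}). We also show that the Bethe vector of an isolated solution is nonzero even if its norm vanishes. The condition is verified for all quantum affine algebras, for the three series of superalgebras whose Drinfeld realisations were found by Xu and Zhang \cite{XZ1}, and for the special linear, orthosymplectic and $D(2,1;\alpha)$ superalgebras. To our knowledge, the theorem is new for general modules over the orthosymplectic superalgebras, for $D(2,1;\alpha)$, and already for the exceptional quantum affine algebras that are not simply laced. We do not prove that the Bethe vectors span the module.

The proof evaluates the Drinfeld currents in a finite dimensional skew polynomial algebra, a form of the functional realisation of Feigin and Odesskii \cite{FO}. The Bethe equations say precisely that the top coefficient on this algebra is a twisted trace. The usual coproduct is conjugate to Drinfeld's coproduct, for which the calculation is easy, and a twisted trace does not see the conjugation. The conjugation goes back to Khoroshkin and Tolstoy \cite{KT}; we obtain it from a linear equation, as in \cite{GTW, He}. The treatment of transfer matrices is modelled on the traces of intertwiners of Etingof and Varchenko \cite{EV}. The induction for the norm follows Korepin's scheme \cite{Ko}, and the use of local algebras follows work on the Gaudin model \cite{MTV}.

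We work over an algebraically closed field $K$ of characteristic zero. Tensor products, brackets and opposite coproducts follow the sign rule for superspaces, and $[x]$ is the parity of $x$.

\section{Bethe vectors for quantum affine superalgebras}\label{sec:BV}

Let $I$ be a finite set, $Q=\bigoplus_{i\in I}\Z\alpha_i$ and $Q_+=\sum_i\Z_{\ge0}\alpha_i$. We order $Q$ by means of $Q_+$. Fix positive integers $d_i$ and rational functions $g_{ij}(x)\in K(x^{d_i})\cap K(x^{d_j})$, finite and nonzero at $0$ and $\infty$, with
\[
g_{ij}(x)\,g_{ji}(x^{-1})=1 .
\]
Let $\U$ be a Hopf superalgebra graded by $Q\times\Z$. The two components of the degree are called weight and loop degree.

\begin{defi}\label{def:DR}
A \emph{Drinfeld realisation} of $\U$ is a set of generators
\[
e_{i,r},\ f_{i,r},\ h_{i,s},\ k_i^{\pm1}\qquad(i\in I,\ r,s\in d_i\Z,\ s\neq0)
\]
of degrees $(\alpha_i,r)$, $(-\alpha_i,r)$, $(0,s)$, $(0,0)$ with the following properties. The elements $e_{i,r}$, $f_{i,r}$ have a parity $[i]$ depending only on $i$. The elements $h_{i,s}$, $k_i$ are even and generate a commutative algebra $\U^0$. The series $e_i(w)=\sum e_{i,r}w^{-r}$, $f_i(w)=\sum f_{i,r}w^{-r}$ and
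\[
\phi^\pm_i(z)=\sum_r\phi^\pm_{i,r}z^{-r}=k_i^{\pm1}\exp\Big(\pm\sum_{s>0}h_{i,\pm s}z^{\mp s}\Big)
\]
satisfy, with $g_{ij}$ expanded in powers of $z^{\mp1}$,
\begin{equation}\label{eq:DR}
\begin{aligned}
\phi_i^\pm(z)e_j(w)&=g_{ij}(z/w)\,e_j(w)\phi_i^\pm(z),\\
\phi_i^\pm(z)f_j(w)&=g_{ij}(z/w)^{-1}f_j(w)\phi_i^\pm(z),\\
[e_{i,r},f_{j,s}]&=\delta_{ij}\,(\phi^+_{i,r+s}-\phi^-_{i,r+s}).
\end{aligned}
\end{equation}
Let $\U^+$ and $\U^-$ be the subalgebras generated by the $e_{i,r}$ and by the $f_{i,r}$, and put $\Omega(h)=\Delta(h)-h\ot1-1\ot h$. The realisation is \emph{compatible} with the coproduct if the following conditions hold.
\begin{enumerate}
\item[(C1)] $\Delta(e_{i,0})=e_{i,0}\ot1+k_i\ot e_{i,0}$ and $\Delta(f_{i,0})=f_{i,0}\ot k_i^{-1}+1\ot f_{i,0}$.
\item[(C2)] For each $i$ there are linear combinations $h_i^\pm$ of the $h_{j,\pm d_i}$ with
\[
[h_i^\pm,e_{i,r}]=e_{i,r\pm d_i},\qquad \Omega(h_i^\pm)\in\bigoplus_{\beta>0}\U^-_{-\beta}\ot\U^+_\beta .
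\]
The component of $\Omega(h_i^+)$ with $\beta=\alpha_i$ is $-f_{i,d_i}\ot e_{i,0}$.
\end{enumerate}
\end{defi}

The relations \eqref{eq:DR} need not be defining relations, so no Serre relations will appear. By $\U_q(\g)$ we mean the Drinfeld--Jimbo superalgebra at level zero, with $q$ generic and with the coproduct of the Chevalley generators as in (C1).

\begin{prop}\label{prop:ex}
$\U_q(\g)$ has a compatible Drinfeld realisation if $\g$ is
\begin{enumerate}
\item[(a)] an affine Lie algebra, twisted or untwisted;
\item[(b)] $\osp(1|2n)^{(1)}$, $\Sl(1|2n)^{(2)}$ or $\osp(2|2n)^{(2)}$;
\item[(c)] $\Sl(m|n)^{(1)}$ with $m\ne n$, $\osp(m|2n)^{(1)}$, or $D(2,1;\alpha)^{(1)}$ with $\alpha$ generic, for any Dynkin diagram for which Drinfeld generators are constructed in \cite{Y99, BFK, HSTY}.
\end{enumerate}
\end{prop}

For example, put $g^{(b)}(x)=(q^bx-1)/(x-q^b)$. For untwisted affine Lie algebras, $d_i=1$ and $g_{ij}=g^{((\alpha_i,\alpha_j))}$. The same formula holds for $\osp(1|2n)^{(1)}$ and $\Sl(1|2n)^{(2)}$, except that $g_{nn}(x)$ is $g^{(2)}(x)/g^{(1)}(x)$ and $g^{(1)}(-x)$ respectively.

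From now on $\U$ has a compatible Drinfeld realisation. Let $\h$ be the span of the $h_i^\pm$. For $h\in\h$ there are $p_i^h(w)\in K[w^{\pm d_i}]$ with
\[
[h,e_i(w)]=p^h_i(w)e_i(w),\qquad [h,f_i(w)]=-p^h_i(w)f_i(w).
\]
All modules are $Q$-graded with finite dimensional weight spaces. On each weight space, $\phi^+_i(z)$ is the expansion of a rational function $\phi_i(z)$; see the proof of Lemma \ref{lem:J}.

Fix a simple module $W$ with weights in $-Q_+$ and $W_0=Kv$, where $v$ is even. We assume that no $e_{i,0}$ or $f_{i,0}$ acts as zero on $W$; in the examples this excludes only one dimensional modules. Let $v^*$ be the functional of weight zero with $v^*(v)=1$, and write
\[
\phi_i(z)v=\psi_i(z)v,\qquad hv=\chi(h)v\quad(h\in\h).
\]
Fix also $u=(u_i)\in(K^\times)^I$. For $\beta=\sum m_i\alpha_i$ put $u^\beta=\prod u_i^{m_i}$, and let $u$ act on vectors of weight $\beta$ by $u^\beta$.

Let $V$ be a finite dimensional simple module, and let $R\in\End(V\ot W)$ be even of weight zero with $R\Delta(x)=\Delta^{op}(x)R$ for all $x\in\U$. The \emph{transfer matrix} and the vacuum block of $R$ are
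\[
\cT=(\str_V\ot1)\big((u\ot1)R\big)\in\End W,\qquad D=(1\ot v^*)R(1\ot v)\in\End V .
\]

We now define the Bethe vectors. Fix $i_1,\dots,i_N\in I$, and put $\alpha_S=\sum_{j\in S}\alpha_{i_j}$ for $S\subset\{1,\dots,N\}$. For $t\in(K^\times)^N$ put
\[
\gamma_{jl}(t)=g_{i_ji_l}(t_j/t_l).
\]
Let $T$ be the open set where all $\gamma_{jl}$ with $j\ne l$ are finite and nonzero. Take two copies of $T$ with coordinates $t$ and $s$. Over their coordinate rings, define superalgebras $A$ and $A'$ with generators $x_j$ and $y_j$ $(1\le j\le N)$ of parity $[i_j]$ and of weights $\alpha_{i_j}$ and $-\alpha_{i_j}$. The relations are $x_j^2=0$, $y_j^2=0$ and, for $j\neq l$,
\[
x_jx_l=(-1)^{[i_j][i_l]}\gamma_{jl}(t)\,x_lx_j,\qquad y_jy_l=(-1)^{[i_j][i_l]}\gamma_{jl}(s)^{-1}y_ly_j .
\]
The increasing monomials $x_S$ and $y_S$ are bases. Let $\tau$ and $\tau'$ be the functionals that vanish on monomials of length less than $N$ and satisfy
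\[
\tau(x_1\cdots x_N)=1,\qquad\tau'(y_1\cdots y_N)=(-1)^{\nu(\nu-1)/2},
\]
where $\nu$ is the number of odd $x_j$. We apply $\tau$ and $\tau'$ to tensor factors without extra signs. A family $p=(p_i)$ with $p_i\in K[w^{\pm d_i}]$ defines a derivation $\delta_p$ of $A$ and of $A'$ by
\[
\delta_p(x_j)=p_{i_j}(t_j)x_j,\qquad\delta_p(y_j)=-p_{i_j}(s_j)y_j .
\]
We write $\delta_h$ for $\delta_{p^h}$. The next lemma is proved in Section \ref{sec:twist}.

\begin{lem}\label{lem:rho}
There are homomorphisms $\rho:\U^+\to A$ and $\rho':\U^-\to A'$ with
\[
\rho(e_{i,r})=\sum_{j:\,i_j=i}t_j^r\,x_j,\qquad\rho'(f_{i,r})=\sum_{j:\,i_j=i}s_j^r\,y_j .
\]
There are unique elements $\Phi=\sum_Sb_S\ot x_S$ and $\Phi'=\sum_Sy_S\ot c_S$ with $b_S\in W_{-\alpha_S}\ot K(t)$, $c_S\in W_{-\alpha_S}^*\ot K(s)$, $b_\emptyset=v$ and $c_\emptyset=v^*$ such that, for all $h\in\h$,
\begin{equation}\label{eq:Phi}
\begin{aligned}
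\big(h-\chi(h)+(1\ot\rho)\Omega(h)\big)\Phi&=-\delta_h(\Phi),\\
\Phi'\big(h-\chi(h)+(\rho'\ot1)\Omega(h)\big)&=\delta_h(\Phi').
\end{aligned}
\end{equation}
They are regular wherever the $\psi_{i_j}(t_j)$, respectively the $\psi_{i_j}(s_j)$, are finite.
\end{lem}

\begin{defi}
The \emph{Bethe vector} and \emph{Bethe covector} are
\[
B(t)=(1\ot\tau)\Phi,\qquad C(s)=(\tau'\ot1)\Phi' .
\]
A point $t\in T$ is \emph{admissible} if all $\psi_{i_j}(t_j)$ are finite and the $N$ pairs $(i_j,t_j^{d_{i_j}})$ are distinct. Two admissible points are \emph{equivalent} if they give the same set of pairs. The \emph{Bethe equations} are
\begin{equation}\label{eq:Bethe}
u_{i_j}\,\psi_{i_j}(t_j)=\prod_{l\ne j}g_{i_ji_l}(t_j/t_l),\qquad1\le j\le N .
\end{equation}
\end{defi}

Equation \eqref{eq:Phi}, for a single generic $h$, computes $B(t)$ by recursion on $|S|$. For $N=1$ one finds $B(t)=\sum_{r>0}t^{-r}f_{i,r}v$ and $C(s)=\sum_{r\ge0}s^{-r}v^*e_{i,r}$. Our main result is as follows.

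\begin{theo}[Main Theorem]\label{main}
Let $\U$ have a compatible Drinfeld realisation, and let $t$ be an admissible solution of \eqref{eq:Bethe}.
\begin{enumerate}
\item If each $\phi_{i_j}(z)$ is regular on $V$ at $z=t_j$, then $\cT B(t)=\Lambda(t)B(t)$ and $C(t)\cT=\Lambda(t)C(t)$, where
\[
\Lambda(t)=\str_V\Big(u\,D\prod_{j=1}^N\phi_{i_j}(t_j)\Big).
\]
\item If $s$ is an admissible solution not equivalent to $t$, then $\langle C(s),B(t)\rangle=0$.
\item The norm of the Bethe vector is
\[
\langle C(t),B(t)\rangle=\prod_{j=1}^N\Big(-\frac{\psi_{i_j}(t_j)}{d_{i_j}}\Big)\cdot
\det\bigg(t_l\frac{\partial}{\partial t_l}\log\frac{\psi_{i_j}(t_j)}{\prod_{m\ne j}\gamma_{jm}(t)}\bigg)_{j,l=1}^N .
\]
\item Suppose that $t$ is isolated. Let $\cO$ be the local algebra of the system \eqref{eq:Bethe} at $t$, and regard $B$ as an element of $W\ot\cO$. Then the map $\cO^*\to W$, $\lambda\mapsto(1\ot\lambda)B$, is injective, and the images for inequivalent isolated solutions are linearly independent. In particular $B(t)\ne0$. Under the assumption of {\rm(1)}, $\cT$ acts on the image of $\cO^*$ as multiplication by $\Lambda\in\cO$.
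\end{enumerate}
\end{theo}

\begin{rem}
Let $V(z)$ be the twist of $V$ in which elements of loop degree $r$ are multiplied by $z^r$. The usual transfer matrices arise from the $R$-matrix on $V(z)\ot W$, after adjoining a formal spectral parameter $z$ to the base field. The regularity assumption in (1) then holds automatically. A spin chain with generic inhomogeneities is the case where $W$ is a tensor product.
\end{rem}

\section{Proof of the main theorem}\label{sec:proof}

We first check the examples. The rest of the section uses only Definition \ref{def:DR}.

\subsection{Coproducts of the Cartan currents}

Let $E_a,F_a$ $(a\in I\cup\{0\})$ be the Chevalley generators of $\U_q(\g)$, and let $\fN^+$, $\fN^-$ be the subalgebras that they generate. The element $E_0$ has loop degree one, and the $E_i$ with $i\in I$ have loop degree zero. We use the following known facts, stated in our normalisation.

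\begin{enumerate}
\item[(i)] $\U_q(\g)$ is generated by elements satisfying \eqref{eq:DR}, where $e_{i,0}$, $f_{i,0}$ are multiples of $E_i$, $F_i$. They are constructed from root vectors, and $k_i^{-1}f_{i,r}\in\fN^+$, $e_{i,-r}k_i\in\fN^-$ for $r>0$. Hence $h_{i,\pm r}\in\fN^\pm$ by \eqref{eq:DR}. See \cite{Be, Da1, Da2} for case (a), and \cite{Y99, BFK, HSTY} for case (c), where we need only $r=1$.
\item[(ii)] $\U_q(\g)$ has the triangular decomposition with outer factors $\fN^\mp$. For homogeneous $x\in\fN^+$, let $r_a(x)k_a\ot E_a$ and $E_ak\ot r'_a(x)$ be the components of $\Delta(x)$ in the indicated degrees, where $k$ is a product of the $k_b$. Then
\begin{equation}\label{eq:skew}
[x,F_a]=c\,r_a(x)k_a+c'\,k_a^{-1}r'_a(x),\qquad c,c'\in K^\times .
\end{equation}
An element of nonzero degree killed by all $r_a$, or by all $r_a'$, is zero. See \cite{Lu} for (a). In case (c) we need the last statement only in loop degree zero, where it is due to Yamane \cite{Y94}.
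\item[(iii)] In case (a), the universal $R$-matrix is a product $\cR^+\cR^0\cR^-$. Here $\cR^\pm-1$ is a series in $\bigoplus_{\beta>0}\U^\pm_{\pm\beta}\ot\U^\mp_{\mp\beta}$, and $\cR^0$ preserves the weights of both factors and commutes with $\U^0\ot\U^0$. The first tensor factors of $\Omega(h_{i,r})$ have negative weight. See \cite{Da0, Da1}.
\end{enumerate}

\begin{proof}[Proof of Proposition \ref{prop:ex}]
Condition (C1) is clear. In all cases one can take for $h_i^\pm$ a multiple of $h_{j,\pm d_i}$, where $j=i$, or $j$ is a neighbour of $i$ if $\alpha_i$ is isotropic. By (ii) and coassociativity, the first tensor factors of $\Delta(x)$, for $x\in\fN^+$, are spanned by iterated $r$-derivatives of $x$ times products of the $k_a$. The second factors are spanned by iterated $r'$-derivatives. In case (c) we use this only when the other factor has loop degree zero.

Suppose first that all $d_i=1$, which covers (c). Let $h=h_{j,1}$. For $i\in I$ we have $[h,F_i]\in Kf_{i,1}\subset k_i\fN^+$. So \eqref{eq:skew} gives $r'_i(h)=0$ and $r_i(h)k_i\in Kf_{i,1}$. Each term of $\Omega(h)$ has a factor of loop degree zero. This cannot be the first factor, since $r'_i(h)=0$ for all $i\in I$. Thus the second factors lie in $\U^+_\beta$ for various $\beta>0$. The corresponding first factors are spanned by elements $yk_\beta$, where $y$ is obtained from $h$ by applying operators $r_i$ with $i\in I$, and $k_\beta$ is the product of the corresponding $k_i$. The operators $r_a$ and $r'_b$ commute up to a scalar, so $r'_i(y)=0$ for $i\in I$. Hence $r_i(y)k_i$ is a multiple of $[y,F_i]$, and $yk_\beta\in\U^-$ by induction. This proves the inclusion in (C2) for $h_{j,1}$. For $h_{j,-1}$ use $\fN^-$ and exchange the tensor factors.

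For the remaining algebras in (a), let $h=h_{j,r}$. By (iii),
\[
(\cR^+)^{-1}\Delta^{op}(h)\cR^+=\cR^0\big(\cR^-\Delta(h)(\cR^-)^{-1}\big)(\cR^0)^{-1}.
\]
The first tensor factors have weights $\ge0$ on the left and $\le0$ on the right. So both sides equal $h\ot1+1\ot h$. Therefore $\Omega(h)=(\cR^-)^{-1}[h\ot1+1\ot h,\cR^-]$, which gives the inclusion.

For (b), Xu and Zhang \cite{XZ1}, using the quantum correspondences of \cite{XZ2}, identify the smash product of $\U_q(\g)$ and a finite group of sign automorphisms with the analogous smash product for $A_{2n}^{(2)}$, $B_n^{(1)}$ or $D_{n+1}^{(2)}$. The identification multiplies each Chevalley generator and each Drinfeld generator by a scalar and a group element. Up to such factors it therefore matches the homogeneous components of $\fN^\pm$ and $\U^\pm$, and by \eqref{eq:skew} also the derivatives $r_a$, $r'_a$. If two nonzero elements of $\U_q(\g)$ differ by a group element, that group element is trivial. So (i), (ii) and the inclusion in (C2) carry over from (a).

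Finally, since $h_i^+\in\fN^+$, the $\alpha_i$-component of $\Omega(h^+_i)$ equals $\lambda f_{i,d_i}\ot e_{i,0}$ for some $\lambda\in K$, by degrees. In $[\Delta h_i^+,\Delta f_{i,0}]=-\Delta f_{i,d_i}$, compare the terms whose second factor has degree $(0,0)$. This gives
\[
-f_{i,d_i}\ot k_i^{-1}+\lambda f_{i,d_i}\ot(k_i-k_i^{-1})=-f_{i,d_i}\ot k_i ,
\]
so $\lambda=-1$.
\end{proof}

\subsection{Triangular twists}\label{sec:twist}

For $S\subset\{1,\dots,N\}$ put $p_S^h(t)=\sum_{j\in S}p^h_{i_j}(t_j)$. This defines a map $P_S:T\to\h^*$.

\begin{lem}\label{lem:generic}
If $S\ne\emptyset$, then $P_S$ is not constant. If $|S|\ge2$, its image has dimension at least two.
\end{lem}
\begin{proof}
Let $j\in S$ and $i=i_j$. The functional $t_j\partial P_S/\partial t_j$ depends only on $t_j$, and takes the values $\pm d_it_j^{\pm d_i}$ on $h_i^\pm$. So it is nonzero, and its direction varies with $t_j$. Two such derivatives, for distinct indices, are therefore generically independent.
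\end{proof}

Every $e_{i,r}$ is obtained from $e_{i,0}$ by applying $\ad h_i^\pm$. Hence (C1) and (C2) imply $\Delta(\U^+)\subset\U\ot\U^+$. Similarly $\Delta(\U^-)\subset\U^-\ot\U$.

Assume for the moment that $\rho$ exists for the sequence $i_1,\dots,i_N$. Then $\rho\circ\ad h=\delta_h\circ\rho$. Put $\Delta_\rho=(1\ot\rho)\Delta:\U^+\to\U\ot A$. For a module $M$, let $A$ act on $M\ot A$ by left multiplication, and define operators
\[
X^0_M(h)=h\ot1+1\ot\delta_h,\qquad X_M(h)=X_M^0(h)+(1\ot\rho)\Omega(h).
\]
The identities $[\Delta h,\Delta h']=0$ and $[\Delta h,\Delta e]=\Delta[h,e]$, as well as coassociativity on $h$, can be written so that the last tensor factor involves only $\U^+$ and $\ad\h$. Applying $\rho$ to that factor gives, for $h,h'\in\h$ and $e\in\U^+$,
\begin{gather}
[X_M(h),X_M(h')]=0,\qquad[X_M(h),\Delta_\rho(e)]=\Delta_\rho([h,e]),\label{eq:flat}\\
X_{M'\ot M}(h)=h\ot1+1\ot X_M(h)+(1\ot\Delta_\rho)\Omega(h).\label{eq:coass}
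\end{gather}

\begin{lem}\label{lem:J}
Over $K(t)$ there is a unique element $J_M=1+\sum_{S\ne\emptyset}J_S\ot x_S$, with $J_S$ an operator of weight $-\alpha_S$ on $M$, such that $X_M(h)J_M=J_MX^0_M(h)$ for all $h\in\h$. It is even. The homomorphism $\Delta^D=J_M^{-1}\Delta_\rho(\cdot)J_M$ is given by
\begin{equation}\label{eq:DD}
\Delta^D(e_{i,r})=e_{i,r}\ot1+\sum_{j:\,i_j=i}t_j^r\,\phi_i(t_j)\ot x_j .
\end{equation}
\end{lem}
\begin{proof}
By Lemma \ref{lem:generic}, choose $h$ such that $p_S^h$ is not constant for any $S\ne\emptyset$. On the space of maps between two weight spaces of $M$, the eigenvalues of $\ad h$ lie in $K$. So $\ad h+p^h_S(t)$ is invertible on it. Hence the equation
\[
[X_M^0(h),J_M]=-(1\ot\rho)\Omega(h)\,J_M
\]
determines the $J_S$ by induction on $|S|$, and the solution is even. For $h'\in\h$, the element $J_M^{-1}X_M(h')J_M-X^0_M(h')$ involves only $x_S$ with $S\neq\emptyset$, and it commutes with $X^0_M(h)$ by \eqref{eq:flat}. It is therefore zero.

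Write $\Delta^D(e_{i,r})=\sum_SY_{r,S}\ot x_S$. The counit axiom gives $Y_{r,\emptyset}=e_{i,r}$. Fix $S$ and restrict to a weight space of $M$. By \eqref{eq:flat}, the map $w^r\mapsto Y_{r,S}$ makes the span of the $Y_{r,S}$ a finite dimensional quotient module of $K(t)[w^{\pm d_i}]$, on which $\ad h+p^h_S(t)$ acts as $p^h_i(w)$. Suppose that this span is nonzero. Comparing joint eigenvalues gives $\kappa\in\h^*$ and $w_0$ algebraic over $K(t)$ with
\[
\kappa(h)+p_S^h(t)=p_i^h(w_0)\quad\text{for all }h\in\h .
\]
The image of $P_S$ then lies in a curve, so $|S|\le1$ by Lemma \ref{lem:generic}.

Let $S=\{j\}$ and $m=i_j$. By (C2), $(\ad h_m^++t_j^{d_m})J_{\{j\}}=f_{m,d_m}$. So $J_{\{j\}}$ has the expansion $\sum_{r>0}t_j^{-r}f_{m,r}$, and (C1) and \eqref{eq:DR} give
\[
Y_{0,\{j\}}=\delta_{im}k_i+[e_{i,0},J_{\{j\}}]=\delta_{im}\,\phi^+_i(t_j).
\]
This also shows that $\phi_i^+(z)$ is rational on each weight space. Applying $\ad X_M^0(h_i^\pm)$ gives \eqref{eq:DD} for all $r$.
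\end{proof}

If $\rho'$ exists, the same proof applies to $A'\ot M$, with $\Delta_{\rho'}=(\rho'\ot1)\Delta$ and $X'_M(h)=\delta_h\ot1+1\ot h+(\rho'\ot1)\Omega(h)$. It gives an element $J'_M$, whose coefficient of $y_j$ is $-\sum_{r\ge0}s_j^{-r}e_{i_j,r}$, such that $(J'_M)^{-1}X'_M(h)J'_M=\delta_h\ot1+1\ot h$ and
\begin{equation}\label{eq:DD'}
(J'_M)^{-1}\Delta_{\rho'}(f_{i,r})J'_M=1\ot f_{i,r}+\sum_{j:\,i_j=i}s_j^r\,y_j\ot\phi_i(s_j).
\end{equation}

Define endomorphisms $\sigma$ of $A$ and $\sigma'$ of $A'$, away from the poles of the $\psi_i$, by
\[
\sigma(x_j)=\psi_{i_j}(t_j)x_j,\qquad\sigma'(y_j)=\psi_{i_j}(s_j)y_j .
\]
They commute with all $\delta_p$.

\begin{proof}[Proof of Lemma \ref{lem:rho}]
We construct $\rho$ by induction on $N$, starting from the counit. Suppose that it exists for $i_1,\dots,i_N$, and let $i=i_0\in I$ be a further index. Choose a weight $\mu$ with $e_{i,0}W_\mu\neq0$, and a minimal $\U^0$-submodule $M\subset W_\mu$ that is not killed by all $e_{i,r}$. The vectors killed by all $e_{i,r}$ form a submodule $M'\subset M$. It contains every proper submodule, so it has codimension one. Let $M_1=\sum_re_{i,r}M$, and choose a $\U^0$-submodule $M_1'\subset M_1$ of codimension one. Then
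\[
L=M/M'\oplus M_1/M_1'
\]
is a two dimensional subquotient of $W$ for the algebra $\U^0\U^+$. On $L$, the $e_{m,r}$ with $m\ne i$ act as zero. Commuting with $h_i^\pm$ shows that $e_{i,r}=t_0^rE$ for some $t_0\in K^\times$ and some $E\ne0$ with $E^2=0$. By \eqref{eq:DR}, $\phi_m(z)E=g_{mi}(z/t_0)E\phi_m(z)$. Twisting $W$ by the loop grading, we can give $t_0$ any value.

The elements $E\ot1$ and $\phi_{i_j}(t_j)\ot x_j$ of $\End L\ot A$ satisfy the relations of the algebra $A$ for the sequence $i_0,\dots,i_N$. Their increasing monomials are linearly independent over $K(t_1,\dots,t_N)$. So \eqref{eq:DD} gives the required homomorphism for every value of $t_0$ and generic $t_1,\dots,t_N$. The image in $A$ of any relation among the $e_{m,r}$ therefore has coefficients that vanish identically. Thus $\rho$ exists, and $\rho'$ is obtained in the same way from \eqref{eq:DD'}.

The elements $\Phi=J_W(v\ot1)$ and $\Phi'=(1\ot v^*)(J'_W)^{-1}$ solve \eqref{eq:Phi}. They are unique by the invertibility argument of Lemma \ref{lem:J}. Since $e_{i,r}v=0$ and $v^*f_{i,r}=0$, equations \eqref{eq:DD} and \eqref{eq:DD'} give
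\begin{equation}\label{eq:vertex}
\Delta_\rho(e)\,\Phi=\Phi\cdot\sigma\rho(e),\qquad\Phi'\,\Delta_{\rho'}(f)=\sigma'\rho'(f)\cdot\Phi'
\end{equation}
for $e\in\U^+$ and $f\in\U^-$. The first equation expresses $e_{i,r}b_S$ in terms of the $b_{S'}$ with $S'\subsetneq S$, with coefficients that are regular wherever the $\psi_{i_j}(t_j)$ are finite. As $W$ is simple, the $e_{i,r}$ have no common kernel on $W_{-\alpha_S}$ for $S\ne\emptyset$. So $b_S$ is regular there, by induction. The same argument applies to $c_S$, since $W=\U^-v$.
\end{proof}

\begin{lem}\label{lem:JV}
If $V$ is finite dimensional and simple, then $J_V$ and $J'_V$ are regular at every $t\in T$ for which all $\phi_{i_j}(t_j)$ are regular on $V$.
\end{lem}
\begin{proof}
The equation $\Delta_\rho(e_{i,r})J_V=J_V\Delta^D(e_{i,r})$ expresses $[e_{i,r},J_S]$ in terms of the $J_{S'}$ with $S'\subsetneq S$, with regular coefficients. An operator of negative weight that supercommutes with all $e_{i,r}$ is zero, because $V$ is generated over $\U^+$ by its lowest weight space. Now use induction on $|S|$. For $J'_V$ use the highest weight space instead.
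\end{proof}

\subsection{Twisted traces}

We allow solutions of \eqref{eq:Bethe} with values in a finite dimensional local $K$-algebra, whose closed point is admissible. Identities between regular functions can be evaluated at such solutions.

\begin{lem}\label{lem:trace}
Let $t$ and $s$ satisfy \eqref{eq:Bethe}. If $a,b\in A$ and $a',b'\in A'$ are homogeneous, with $a$ of weight $\beta$ and $a'$ of weight $-\beta$, then
\[
\tau(ab)=(-1)^{[a][b]}u^\beta\,\tau(b\,\sigma(a)),\qquad
\tau'(b'a')=(-1)^{[a'][b']}u^{\beta}\,\tau'(\sigma'(a')\,b').
\]
\end{lem}
\begin{proof}
The first identity is multiplicative in $a$. So it suffices to take $a=x_j$, and for $b$ the product of the other generators. Then $x_jb=(-1)^{[x_j][b]}\prod_{l\ne j}\gamma_{jl}(t)\,bx_j$, and the identity is \eqref{eq:Bethe}. The second is proved in the same way.
\end{proof}

\begin{prop}\label{prop:eigen}
Let $t$ be a solution of \eqref{eq:Bethe}, with values in a local algebra as above, at which all $\phi_{i_j}(t_j)$ are regular on $V$. Then $\cT B(t)=\Lambda(t)B(t)$ and $C(t)\cT=\Lambda(t)C(t)$.
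\end{prop}
\begin{proof}
We first work over $K(t)$, without imposing \eqref{eq:Bethe}. Label the factors of $V\ot W\ot A$ by $1,2,3$, write $J=(J_V)_{13}$, and put
\[
\Theta=R_{12}\Phi_{23},\qquad\widetilde\Theta=J^{-1}\,\Theta\,\sigma(J).
\]
These are elements of weight zero in $\End V\ot W\ot A$, viewed as maps $V\ot A\to V\ot W\ot A$. Let $X_V^\sigma(h)$ be defined as $X_V(h)$, with $\sigma\rho$ in place of $\rho$. By \eqref{eq:Phi}, \eqref{eq:coass} and \eqref{eq:vertex},
\begin{equation}\label{eq:inter}
X_{V\ot W}(h)\,\Phi_{23}=\Phi_{23}\big(\chi(h)+X_V^\sigma(h)\big).
\end{equation}
The operator $R$ intertwines $X_{V\ot W}(h)$ with $X_{W\ot V}(h)$, the latter acting on the factors $2,1,3$. Expand $X_{W\ot V}(h)$ by \eqref{eq:coass} and conjugate by $J$. Lemma \ref{lem:J} gives
\begin{equation}\label{eq:Theta}
\Big(\ad h_1+h_2-\chi(h)+\delta_h+\big((1\ot\Delta^D)\Omega(h)\big)_{213}\Big)\widetilde\Theta=0 .
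\end{equation}

Let $\widetilde\Theta_{S,\mu}$ be the part of the coefficient of $x_S$ that has weight $\mu$ in $\End V$. By \eqref{eq:DD}, the last term of \eqref{eq:Theta} contributes to the component $(S,\mu)$ only from components $(S',\mu')\ne(S,\mu)$ with $S'\subset S$ and $\mu'\le\mu$. For $S\neq\emptyset$ and suitable $h$, the sum of the other terms acts invertibly on the component $(S,\mu)$. The coefficient of $x_\emptyset$ is $R(1\ot v)$. It has components only for $\mu\ge0$, and the one for $\mu=0$ is $D\ot v$. By induction, $\widetilde\Theta_{S,\mu}=0$ unless $\mu\ge0$.

It follows that the part of $\widetilde\Theta$ with $\mu=0$ satisfies \eqref{eq:Theta} with the term $e_{i,r}\ot1$ omitted from \eqref{eq:DD}, and that it is determined by this equation and by $D\ot v$. For $S=\emptyset$ the equation says that $D$ commutes with $\h$. The operators $\phi_{i_j}(t_j)$ commute with $\h$ and with each other. Comparing with \eqref{eq:Phi}, we conclude that
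\begin{equation}\label{eq:diag}
\widetilde\Theta_{S,0}=\Big(\prod_{j\in S}\phi_{i_j}(t_j)\Big)D\ot b_S .
\end{equation}

By Lemmas \ref{lem:rho} and \ref{lem:JV}, we may now specialise $t$ to the given solution. Define $\operatorname{Tr}(m\ot w\ot a)=\str_V(um)\,\tau(a)\,w$. If $m'\in\End V$ has weight $-\beta$, then $\str(um'm)=(-1)^{[m][m']}u^{-\beta}\str(umm')$. Together with Lemma \ref{lem:trace}, this gives
\[
\operatorname{Tr}(Y_{13}\,\Xi)=\operatorname{Tr}(\Xi\,\sigma(Y)_{13})
\]
for all $\Xi$ and all even $Y\in\End V\ot A$ of weight zero. Therefore
\[
\cT B(t)=\operatorname{Tr}\Theta=\operatorname{Tr}\big(J\,\widetilde\Theta\,\sigma(J)^{-1}\big)=\operatorname{Tr}\widetilde\Theta=\Lambda(t)B(t),
\]
by \eqref{eq:diag}, since only $\mu=0$ contributes to the supertrace.

For the covector, work on $A'\ot V\ot W$ with $\Theta'=\Phi'_{13}R_{23}$ and $J'=(J'_V)_{12}$. The same argument, using \eqref{eq:DD'}, shows that $\sigma'(J')^{-1}\Theta'J'$ has components only for $\mu\le0$, and that its part with $\mu=0$ is $\sum_Sy_S\ot D\prod_{j\in S}\phi_{i_j}(t_j)\ot c_S$. The second identity of Lemma \ref{lem:trace} then removes the conjugation.
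\end{proof}

\subsection{Scalar products}

Consider the element
\[
\cS=\Phi'_{12}\Phi_{23}\in A'\ot A,\qquad\text{so that}\quad\langle C(s),B(t)\rangle=(\tau'\ot\tau)(\cS).
\]
Put $\omega(h)=(\rho'\ot\rho)\Omega(h)$, and let $\delta_p$ act on $A'\ot A$ as a derivation. The eigenvalue of $\delta_h$ on $y_{S'}\ot x_S$ is $p^h_S(t)-p^h_{S'}(s)$. As in Lemma \ref{lem:J}, over $K(s,t)$ there is a unique $Z\in A'\ot A$ with constant term $1$ such that
\[
\delta_h(Z)+\omega(h)Z=0\qquad(h\in\h).
\]
It is even of weight zero.

The derivation of \eqref{eq:inter} is also valid with $A'$ in place of $V$, and $\Phi'$ satisfies the mirror identity. Both identities concern the operator on $A'\ot W\ot A$ defined by $(\Delta\ot1)\Delta(h)$. Composing them gives
\[
\delta_h(\cS)+\sigma'(\omega(h))\,\cS-\cS\,\sigma(\omega(h))=0 .
\]
This equation has a unique solution with constant term $1$. Hence
\begin{equation}\label{eq:sum}
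\cS=\sigma'(Z)\,\sigma(Z)^{-1}.
\end{equation}
This is a general form of the sum formula of \cite{Ko, Re}. We next find the poles of $Z$.

\begin{lem}\label{lem:poles}
Every polar divisor of $Z$ in $T\times T$ is a component of $\{s_l^d=t_j^d\}$ for some $l,j$ with $i_l=i_j$, where $d=d_{i_j}$. At the generic point of such a component,
\begin{equation}\label{eq:local}
Z=Z^\circ\Big(1+\frac{s_l^d}{t_j^d-s_l^d}\,y_l\ot x_j\Big)\qquad\text{with $Z^\circ$ regular.}
\end{equation}
\end{lem}
\begin{proof}
Fix an irreducible divisor. Call a pair $(S',S)$ of nonempty sets with $\alpha_{S'}=\alpha_S$ \emph{resonant} if $P_S(t)=P_{S'}(s)$ on the divisor. For generic $h$, the eigenvalues of $\delta_h$ for all non-resonant pairs are units in the local ring of the divisor. So $Z$ is regular if no pair is resonant.

A pair with $|S|\ge2$ is never resonant. Indeed, the divisor dominates one factor of $T\times T$, say the one with coordinates $s$. The maps $P_S$ and $P_{S'}$ have images with the same closure. So resonance would give a divisor contained in a generic fibre of $P_S$, contrary to Lemma \ref{lem:generic}. A pair $(\{l\},\{j\})$ is resonant exactly when $s_l^d=t_j^d$ on the divisor, and then no other pair is resonant.

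In that case let $\xi=y_l\ot x_j$, and let $\lambda$ be the coefficient of $\xi$ in $\omega(h)$. We can solve $\delta_h(Z^\circ)+\omega(h)Z^\circ=\lambda Z^\circ\xi$ recursively over the local ring, with constant term $1$ and with zero coefficient of $\xi$. By uniqueness $Z=Z^\circ(1+\zeta\xi)$, where $\zeta$ is the coefficient of $\xi$ in $Z$. Condition (C2) gives $(t_j^d-s_l^d)\zeta=s_l^d$.
\end{proof}

If $s$ and $t$ satisfy \eqref{eq:Bethe}, then Lemma \ref{lem:trace} gives
\begin{equation}\label{eq:cyc}
(\tau'\ot\tau)(\sigma'(Y)\,\Xi)=(\tau'\ot\tau)(\Xi\,\sigma(Y))
\end{equation}
for all $\Xi\in A'\ot A$ and all even $Y$ of weight zero.

\begin{prop}\label{prop:orth}
Let $s$ and $t$ be solutions of \eqref{eq:Bethe} with values in a local algebra. For every family $p=(p_i)$ with $p_i\in K[w^{\pm d_i}]$,
\[
\Big(\sum_jp_{i_j}(t_j)-\sum_jp_{i_j}(s_j)\Big)\,\langle C(s),B(t)\rangle=0 .
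\]
\end{prop}
\begin{proof}
The element $\omega_p=-\delta_p(Z)Z^{-1}$ is regular on $T\times T$. This follows from Lemma \ref{lem:poles}, because $(y_l\ot x_j)^2=0$ and $t_j^d-s_l^d$ divides $p_{i_j}(t_j)-p_{i_j}(s_l)$. By \eqref{eq:sum},
\[
\delta_p(\cS)=\cS\,\sigma(\omega_p)-\sigma'(\omega_p)\,\cS .
\]
Evaluate at $(s,t)$ and apply $\tau'\ot\tau$. The right side vanishes by \eqref{eq:cyc}.
\end{proof}

For $j\ne l$ put $\kappa_{jl}=t_j\,\partial\log\gamma_{jl}/\partial t_j$. Since $\gamma_{jl}\gamma_{lj}=1$, we have $\kappa_{jl}=\kappa_{lj}$. For variables $z_1,\dots,z_N$, define the matrix $G(z)$ by
\[
G_{jl}=\kappa_{jl}\quad(j\ne l),\qquad G_{jj}=z_j-\sum_{l\ne j}\kappa_{jl}.
\]
The matrix in Theorem \ref{main}(3) is $G(z)$ with $z_j=t_j\psi'_{i_j}(t_j)/\psi_{i_j}(t_j)$.

\begin{prop}\label{prop:norm}
The formula of Theorem \ref{main}{\rm(3)} holds for every solution $t$ of \eqref{eq:Bethe} with values in a local algebra.
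\end{prop}
\begin{proof}
The element $Z$ does not depend on $W$. So we may study the right side of \eqref{eq:sum} with free parameters $a_j,z_j$, by redefining
\[
\sigma(x_j)=a_jx_j,\qquad\sigma'(y_j)=a_j'y_j,\qquad a'_j=a_j\big(1+z_j(s_j/t_j-1)\big).
\]
The resulting element $\cS$ is a polynomial in $a$ and $z$. Work near a point $s=t$ at which the pairs $(i_j,t_j^{d_{i_j}})$ are distinct. The only possible polar divisors through it are the $s_j=t_j$. Put $\xi_j=y_j\ot x_j$ and $d=d_{i_j}$. Along $s_j=t_j$, equation \eqref{eq:local} gives
\begin{equation}\label{eq:Sloc}
\cS=\sigma'(Z^\circ)\Big(1+(a'_j-a_j)\frac{s_j^d}{t_j^d-s_j^d}\,\xi_j\Big)\sigma(Z^\circ)^{-1},
\end{equation}
which is regular. So $\cS$ is regular at $s=t$. The actual norm $\langle C(t),B(t)\rangle$ is the value of $(\tau'\ot\tau)(\cS)$ at $s=t$, $a_j=\psi_{i_j}(t_j)$ and $z_j=t_j\psi'_{i_j}(t_j)/\psi_{i_j}(t_j)$.

Let $F_N(z)$ be the value of $(\tau'\ot\tau)(\cS)$ at $s=t$ and $a_j=u_{i_j}^{-1}\prod_{l\ne j}\gamma_{jl}(t)$. In view of \eqref{eq:Bethe}, it suffices to prove that, identically in $t$ and $z$,
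\begin{equation}\label{eq:F}
F_N(z)=\prod_j(-a_j/d_{i_j})\cdot\det G(z).
\end{equation}
This is trivial for $N=0$. Let $N\ge1$, and use induction.

First take $z=0$, so that $a'=a$, and let $s=\lambda t$ with $\lambda$ generic. Then $\gamma_{jl}(s)=\gamma_{jl}(t)$, so Lemma \ref{lem:trace} and \eqref{eq:cyc} hold for the present $\sigma$ and $\sigma'$. Hence
\[
(\tau'\ot\tau)(\cS)=(\tau'\ot\tau)\big(\sigma(Z)^{-1}\sigma(Z)\big)=0 .
\]
Specialising to $\lambda=1$ gives $F_N(0)=0$. Also $\det G(0)=0$, since the rows of $G(0)$ sum to zero.

Next we differentiate \eqref{eq:Sloc} with respect to $z_j$. Since $\partial a_j'/\partial z_j$ vanishes at $s_j=t_j$, we obtain
\[
\frac{\partial\cS}{\partial z_j}\Big|_{s_j=t_j}=-\frac{a_j}{d}\,\sigma'(Z^\circ)\,\xi_j\,\sigma(Z^\circ)^{-1}.
\]
Monomials containing $x_j$ or $y_j$ are killed by $\xi_j$. So we may replace $Z^\circ$ here by the element $Z$ for the sequence with $i_j$ omitted. Moving $y_j$ to the left and $x_j$ to the right gives
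\[
-\frac{a_j}{d}\,(y_j\ot1)\,\widetilde\cS\,(1\ot x_j),
\]
where $\widetilde\cS$ is the element $\cS$ for the shorter sequence, with parameters
\[
\tilde a_l=a_l/\gamma_{lj}(t),\qquad\tilde a'_l=a'_l/\gamma_{lj}(s).
\]
The $\tilde a_l$ are exactly the values used to define $F_{N-1}$. The corresponding $\tilde z_l$ are regular at $s=t$, where they equal $z_l-\kappa_{lj}$.

At $s=t$ the $\xi_l$ commute, and $(\tau'\ot\tau)(\xi_1\cdots\xi_N)=1$. Moreover
\[
(y_j\ot1)\Big(\prod_{l\ne j}\xi_l\Big)(1\ot x_j)=\Big(\prod_{l\ne j}\gamma_{lj}\Big)\,\xi_1\cdots\xi_N .
\]
Therefore $\partial F_N/\partial z_j=-(a_j/d)\prod_{l\ne j}\gamma_{lj}\cdot F_{N-1}(\tilde z)$. The matrix $G(\tilde z)$ for the shorter sequence is $G(z)$ with the $j$-th row and column deleted. By induction, the two sides of \eqref{eq:F} have the same partial derivatives in $z$. They agree at $z=0$, so they are equal.
\end{proof}

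\subsection{Proof of Theorem \ref{main}}

Part (1) is Proposition \ref{prop:eigen}, and part (3) is Proposition \ref{prop:norm}. If $s$ and $t$ are inequivalent, we can choose $p$ so that the first factor in Proposition \ref{prop:orth} is nonzero. This proves (2).

For (4), take independent copies $s$ and $t$ of the coordinates in $\cO$, and put
\[
H=\langle C(s),B(t)\rangle\in\cO\ot\cO .
\]
The pairs $(i_l,t_l^{d_{i_l}})$ are distinct at the closed point. So for each $j$, Hermite interpolation gives a family $p$ with $\sum_lp_{i_l}(t_l)=t_j$ in $\cO$. By Proposition \ref{prop:orth}, $(t_j-s_j)H=0$ for all $j$. Thus $H$ defines an $\cO$-linear map $\cO^*\to\cO$.

The algebra $\cO$ is a finite dimensional complete intersection. Hence it has a Frobenius form $\varepsilon$, and in characteristic zero the Jacobian of its defining equations is nonzero in $\cO$ \cite{SS}. Let $\{o_k\}$ and $\{o^k\}$ be dual bases for $\varepsilon$. Since $\cO^*\cong\cO$ as a module, we have $H=\sum_k\theta o_k\ot o^k$ for some $\theta\in\cO$. Multiplying the two factors gives
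\[
\langle C(t),B(t)\rangle=\theta\sum_ko_ko^k\quad\text{in }\cO .
\]
By Proposition \ref{prop:norm}, the left side is a unit times the Jacobian, so it is nonzero. For $o\in\cO$, the number $\varepsilon(o\sum_ko_ko^k)$ is the trace of multiplication by $o$. So the maximal ideal annihilates $\sum_ko_ko^k$. It follows that $\theta$ is a unit and that $H$ is nondegenerate. The map $\cO^*\to\cO$ defined by $H$ factors through $\lambda\mapsto(1\ot\lambda)B$, which is therefore injective. Taking for $\lambda$ the evaluation at the closed point gives $B(t)\ne0$.

If $\cO'$ is the local algebra of an inequivalent isolated solution, then $\langle C(s),B(t)\rangle=0$ in $\cO'\ot\cO$, because the first factor in Proposition \ref{prop:orth} can be made a unit. Together with the nondegeneracy of $H$, this proves the linear independence. The last assertion of (4) is Proposition \ref{prop:eigen} over $\cO$. \qed

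\medskip

We close with the question of completeness. By Theorem \ref{main}(4), the number of inequivalent isolated admissible solutions, counted with multiplicity, is at most $\dim W_{-\alpha_{i_1}-\dots-\alpha_{i_N}}$. The vectors in (4) span this weight space exactly when equality holds. Completeness is thus reduced, in all the types of Proposition \ref{prop:ex}, to counting solutions of \eqref{eq:Bethe}. We have not carried out this count.

\end{document}
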